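\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\newtheorem*{theo*}{Theorem}
\newtheorem*{prop*}{Proposition}
\newtheorem*{corol*}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Mer}{\mathrm{Mer}}
\newcommand{\pdR}{\pi_{\mathrm{dR}}}
\newcommand{\pHT}{\pi_{\mathrm{HT}}}

\title{On the algebraicity of the quotients of Rapoport-Zink spaces by Schottky groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\parbox{14cm}{\small
\textbf{Abstract} : \it Let $F$ be a $p$-adic field. The basic Rapoport-Zink spaces for $\mathrm{GL}_2(F)$ of even dimension carry an action of $\SL_2(F)$, and may be divided by any cocompact Schottky group $\Gamma$. We prove that the quotient has a non-constant meromorphic function if and only if $\Gamma$ is arithmetic. Thus Mumford's algebraization theorem, which holds for all $\Gamma$ on the Drinfeld half plane, fails on these spaces for every non-arithmetic $\Gamma$. The proof uses the Hodge-Tate period map to show that the quotient is pseudoconcave. One meromorphic function is then enough to algebraize the whole tower with its Hecke correspondences, and the traces of $\Gamma$ can be read at their fixed points.}
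\end{center}

\tableofcontents

\vspace{1cm}

\noindent\textbf{\textsc{Introduction:}} Let $F$ be a finite extension of $\mathbb Q_p$ and let $\Gamma\subset \SL_2(F)$ be a cocompact Schottky group, ie. a discrete, cocompact and torsion-free subgroup. Mumford proved in \cite{mumford} that the quotient of the $p$-adic half plane by $\Gamma$ is an algebraic curve. Mustafin \cite{mustafin} and Kurihara \cite{kurihara} extended this to Drinfeld spaces of any dimension. No arithmetic hypothesis is needed, and in fact most Schottky groups are not arithmetic: they vary in continuous families \cite{lubotzky}, whereas the arithmetic ones form countably many conjugacy classes.

By \cite{drinfeld}, the half plane is a moduli space of $p$-divisible groups. Rapoport and Zink \cite{RZ} attached such a space to every local datum of EL or PEL type, together with an action of a $p$-adic group $J$. When the datum is basic, their uniformization theorem identifies the quotients by suitable arithmetic lattices of $J$ with formal completions of Shimura varieties. This raises the problem of extending Mumford's theorem: \emph{for which lattices of $J$ is the quotient of a Rapoport-Zink space algebraizable?} If $J$ is simple of rank at least two, all lattices are arithmetic by Margulis' theorem \cite{margulis}, so the problem concerns mainly the groups of rank one. Mumford's method relies on Grothendieck's existence theorem and requires the formal scheme to be $p$-adic, which seldom happens. Outside of the Drinfeld case, we do not know of any non-arithmetic lattice for which the question had been decided.

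We answer it, up to commensurability, for the basic Rapoport-Zink spaces of EL type attached to $\mathrm{GL}_2(F)$. They depend on a set $\Sigma$ of $d$ embeddings of $F$, and have dimension $d$. If $d$ is odd then $J$ is compact modulo its center, so we assume that $d\geq 2$ is even. We work with a connected component $M$ of the space at infinite level. It has commuting actions of two copies $J$ and $G$ of $\SL_2(F)$, acting respectively by quasi-isogenies and on the level structure. For $\Gamma\subset J$ as above and $K\subset G$ open compact, we obtain a smooth connected analytic space
$$S_K:=\Gamma\backslash M/K$$
over $\mathbb C_p$. The first example is $F=\mathbb Q_{p^2}$ and $d=2$. There the reduced special fiber is a tree of projective lines, and the arithmetic quotients include the tubes over the supersingular loci of Hilbert modular surfaces at an inert prime, see \cite{BG}.

\begin{theo*}
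The space $S_K$ has a non-constant meromorphic function if and only if $\Gamma$ is arithmetic. In this case, its meromorphic functions form a finitely generated field of transcendence degree $d$ over $\mathbb C_p$.
\end{theo*}

There is no condition on $p$ nor on the ramification of $F$. The existence of functions for arithmetic $\Gamma$ comes from \cite{RZ}, and our main contribution is the opposite implication.

\begin{corol*}
Assume that $\Gamma$ is not arithmetic. Then every morphism from $S_K$ to an algebraic variety is constant, the quotient of the formal Rapoport-Zink space by $\Gamma$ is not algebraizable, and $S_K$ carries no non-zero meromorphic automorphic form of non-zero weight.
\end{corol*}

We do not determine which members of an arithmetic commensurability class give an algebraizable quotient, and we do not treat other groups than $\mathrm{GL}_2$.

The space $S_K$ is not proper. Our first step is to show that it behaves like a pseudoconcave complex manifold.

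\begin{prop*}
For any $\Gamma$ and any line bundle $\mathcal L$ on $S_K$, we have $\dim \mathrm H^0(S_K,\mathcal L^m)=O(m^d)$.
\end{prop*}

The reason is that the Hodge-Tate period map of $\Gamma\backslash M$ has compact fibers, and that its image contains projective lines in all coordinate directions. The passage from a maximum principle to a bound on function fields is the method of Siegel, Andreotti and Grauert \cite{AG,andreotti}. Analogues for formal schemes are found in \cite{hartshorne} and \cite{BC}.

Assume now that a non-constant meromorphic function exists. Its translates under $G$ generate the coverings in the tower, so that the tower comes from étale coverings of an algebraic variety $U$. Playing Hecke translates against a dimension bound is also the strategy of \cite{CDT}, and fields with an action of a $p$-adic group were related to uniformization in \cite{PSS}. We obtain a local system of rank two on $U$. It does not come from a curve because $M$ contains no disc. By a theorem of Corlette and Simpson \cite{CS}, it is integral and all its conjugates underlie variations of Hodge structure. Lastly, every $\gamma\in\Gamma$ gives a fixed point of a Hecke correspondence $g\in G$ with $\tr(g)=\tr(\gamma)$. For sufficiently many $\gamma$, the Hodge metric at this point bounds the trace at the archimedean places, and strong approximation bounds it at all finite places but one. We conclude as in Takeuchi's criterion for Fuchsian groups \cite{takeuchi}.\\

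\noindent\textbf{\textsc{Notations:}} We write $C:=\mathbb C_p$ and we fix a field isomorphism $C\simeq\mathbb C$. We fix a set $\Sigma$ of $\mathbb Q_p$-embeddings $F\to C$, of cardinality $d=2e\geq 2$. Analytic spaces are taken over $C$ in the sense of \cite{berkovich}, and are also seen as diamonds \cite{scholze}. Topological notions refer to the Berkovich topology. The closed disc of radius $R$ is $\mathbb D_R$, and $\mathbb D:=\mathbb D_1$. If $S$ is smooth and connected, $\Mer(S)$ is its field of meromorphic functions. For a number field $k$ and a prime $\mathfrak p$, the ring of elements which are integral outside $\mathfrak p$ is $\mathcal O_k[1/\mathfrak p]$.

\section{The basic Rapoport-Zink tower for $\mathrm{GL}_2(F)$ and its quotients}

\subsection{The space $M$ and its period maps}

For $Z$ a perfectoid space over $C$, let $X_Z$ be the relative Fargues-Fontaine curve with coefficients in $F$, see \cite{FF} and \cite{FS} Chapter II. Each embedding $\tau:F\to C$ gives a divisor $\infty_\tau$ of degree one, and these divisors are pairwise disjoint. We choose $t_\tau\in \mathrm H^0(X_C,\mathcal O(1))$ with divisor $\infty_\tau$, and we define
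$$M(Z):=\Big\{x:\mathcal O^2\to\mathcal O(e)^2 \text{ on } X_Z \;\Big|\; \det(x)=\prod_{\tau\in\Sigma}t_\tau\Big\}.$$
We think of $x$ as a $2\times 2$ matrix. The group $J:=\SL_2(F)$ acts by left multiplication, and $G:=\SL_2(F)$ by right multiplication. By \cite{SW13} Theorem 6.5.4, $M$ is a fiber of the determinant map on a Rapoport-Zink space at infinite level. The underlying moduli problem concerns isoclinic $p$-divisible groups of height $2[F:\mathbb Q_p]$ with an action of $\mathcal O_F$ of signature $\Sigma$.

For $\tau\in\Sigma$, the matrix $x$ has rank one along $\infty_\tau$. Its images and its kernels define respectively the two period maps
$$\pdR,\pHT:M\to(\mathbb P^1)^\Sigma.$$
We let $\SL_2(F)$ act on the factor of index $\tau$ through $\tau$. The following theorem collects the known properties that we need.

\begin{theo}\label{Known}
The following statements hold.
\begin{enumerate}[label=\upshape(\arabic*),noitemsep]
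\item The two period maps have the same image $\Omega$, which is open. The map $\pdR$ is a $J$-equivariant $G$-torsor over $\Omega$, and $\pHT$ is a $J$-torsor over $\Omega$.
\item Every point of $\Omega$ has an affinoid neighborhood over which these torsors admit a reduction to an open compact subgroup.
\item For $K\subset G$ open compact, $M_K:=M/K$ is a smooth separated analytic space without boundary, and $\pdR:M_K\to\Omega$ is étale.
\item The spaces $M_K$ are connected.
\end{enumerate}
\end{theo}

For (1) and (3) we refer to \cite{SW20} Lectures 23 and 24. Note that taking the adjugate matrix exchanges the two period maps. Point (2) is the local existence of lattices in $p$-adic local systems, see \cite{dejong} Section 4. Point (4) is proved in \cite{chen} when $F$ is unramified, and in \cite{GL,GLX} in general.

\begin{lem}\label{Cross}
After an affine change of coordinate on each factor $\mathbb P^1$, there exists $R>1$ such that $\Omega$ contains
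$$T:=\bigcup_{i=1}^d \mathbb D_R^{\,i-1}\times\mathbb P^1\times\mathbb D_R^{\,d-i}.$$
\end{lem}

\begin{proof}
Let $I\subset\Sigma$. A point $y\in(\mathbb P^1)^I$ defines the subsheaf $\mathcal E_y\subset\mathcal O(e)^2$ of sections whose value at $\infty_\tau$ lies in the line $y_\tau$ for all $\tau\in I$. It has degree $d-\#I$. Let $\Omega_I$ be the locus where it is semistable. It is open by \cite{KL}, and $\Omega=\Omega_\Sigma$.

We use the classification of vector bundles of \cite{FF}. A subsheaf of colength one in $\mathcal O(n+\frac12)$ has degree $2n$ and contains no line bundle of degree $>n$, so it is always semistable. The subsheaf of colength one in $\mathcal O(n)^2$ defined by a line at $\infty_\tau$ is semistable unless this line is defined over $\tau(F)$. By induction on $\#I$, the set $\Omega_I(C)$ is dense in $\mathbb P^1(C)^I$. Moreover, if $\#I=d-1$ then the whole preimage of $\Omega_I$ in $(\mathbb P^1)^\Sigma$ lies in $\Omega$. By density, some point of $C^d$ projects into $\Omega_I$ for each of the $d$ subsets $I$ of cardinality $d-1$. The same holds for a small polydisc around this point, which we rescale to $\mathbb D_R^d$.
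\end{proof}

\subsection{Quotients by Schottky groups}

From now on, $\Gamma\subset J$ is a discrete, cocompact and torsion-free subgroup. It is a finitely generated free group. By the Borel density theorem (\cite{margulis} Chapter II.4), its subgroups of finite index are Zariski dense in $\mathrm{Res}_{F/\mathbb Q_p}\SL_2$, hence also in $\SL_2(C)^\Sigma$.

\begin{defi}\label{Arithmetic}
We say that $\Gamma$ is \textbf{arithmetic} if there exist a totally real number field $k$ which is dense in $F$, a totally definite quaternion $k$-algebra $A\subset \mathrm M_2(F)$ and an $\mathcal O_k[1/\mathfrak p]$-order $\mathcal O\subset A$ such that $\Gamma$ is commensurable with the group $\mathcal O^1$ of elements of reduced norm one. Here $\mathfrak p$ is the prime defined by the inclusion $k\subset F$.
\end{defi}

By Theorem \ref{Known} (2) applied to $\pHT$, the group $J$ acts properly on $M$, hence on $M_K$. Therefore $\Gamma$ acts freely and properly discontinuously on $M_K$. The quotient $S_K:=\Gamma\backslash M_K$ is smooth, connected, without boundary and of dimension $d$. The map $\Gamma\backslash M\to S_K$ is a $K$-torsor.

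\begin{lem}\label{Proper}
Every point of $\Omega$ has an affinoid neighborhood $W$ whose preimage under $\pHT:\Gamma\backslash M\to\Omega$ is the limit of a tower of surjective finite étale maps over $W$.
\end{lem}

\begin{proof}
Choose $W$ over which the $J$-torsor comes from a torsor under an open compact subgroup $J_0$. The preimage of $W$ is the associated bundle with fiber $\Gamma\backslash J$. Since $\Gamma$ is cocompact, this fiber is a limit of finite $J_0$-sets.
\end{proof}

\begin{lem}\label{NoDisc}
Let $f:\mathbb D\to S_K$ be a morphism. If the covering $S_{K'}\to S_K$ splits over $\mathbb D$ for all open subgroups $K'\subset K$, then $f$ is constant.
\end{lem}

\begin{proof}
After shrinking the disc we may lift $f$ to $M_K$. By hypothesis it then lifts to $M=\varprojlim M_{K'}$. The pushforward of $\mathcal O(e)$ to the curve with coefficients in $\mathbb Q_p$ is semistable of slope $e/[F:\mathbb Q_p]\in(0,1]$. Its space of sections is thus a perfectoid open polydisc, by \cite{FS} Proposition II.2.5. Hence the $C$-points of $M$ are separated by functions which have a $p^n$-th root for every $n$. Let $h$ be the pullback of such a function to $\mathbb D$. If $h\neq0$ then $h$ has no zero, so that $h=h_n^{p^n}$ for some unit $h_n$. The logarithmic derivative of a unit on $\mathbb D$ has norm at most $1$. Therefore $|h'/h|\leq|p|^n$ for all $n$, and $h$ is constant.
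\end{proof}

\section{Meromorphic functions on the quotients}

In this section, $q:\widetilde S\to S$ and $\pi:\widetilde S\to\Omega$ denote one of the two following data:
\begin{enumerate}[label={--},noitemsep]
\item $S=S_K$, $\widetilde S=\Gamma\backslash M$ and $\pi=\pHT$,
\item $S=\widetilde S=\Omega$, and both maps are the identity.
\end{enumerate}
In both cases $q$ is open, and $\pi$ satisfies the conclusion of Lemma \ref{Proper}. In particular $\pi$ is topologically proper and surjective. Our goal is the following estimate.

\begin{prop}\label{Dimension}
There exist a constant $c$, and an integer $a(\mathcal L)\geq1$ for each line bundle $\mathcal L$ on $S$, such that for all $\mathcal L,\mathcal L'$ and $m\geq0$ we have
$$\dim \mathrm H^0(S,\mathcal L^m\otimes\mathcal L')\leq c\,\big(m\,a(\mathcal L)+a(\mathcal L')\big)^d.$$
\end{prop}

\subsection{A maximum principle}

We first make some choices which do not depend on any line bundle. We use the coordinates of Lemma \ref{Cross}. Let $\xi$ be the Gauss point of $\mathbb D^d$, and consider the compact sets
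$$P:=q(\pi^{-1}(\xi)),\qquad Q:=q(\pi^{-1}(\mathbb D_R^d)).$$
Since $R>1$, the set $Q$ is a neighborhood of $P$. We cover $P$ by finitely many connected affinoid domains $V_\nu$, each of which lies in the interior of a connected affinoid domain $V'_\nu\subset Q$.

We cover $T$ by the interiors of finitely many affinoids $W_j$ as in Lemma \ref{Proper}. By \cite{scholze} Lemma 15.3, $W_j$ has a pro-finite étale cover which is affinoid perfectoid. Let $\widehat W_j$ be its fiber product with $\pi^{-1}(W_j)$. It is affinoid perfectoid, it surjects onto $\pi^{-1}(W_j)$, and its functions are uniform limits of functions on finite étale covers of $W_j$.

Let $\mathcal L$ be a line bundle on $S$. We choose a continuous metric on $\mathcal L$ over the union of the images of the $\widehat W_j$, which is a compact set containing $Q$. On each $\widehat W_j$ we choose finitely many sections $t$ generating $\mathcal L^{-1}$, which is possible by \cite{KL}. We do the same on each $V_\nu'$, with $d+1$ sections. Let $a(\mathcal L)\geq 1$ be an integer such that $|\log\max_t\|t\||\leq a(\mathcal L)$ for each of these families. Given $\mathcal L,\mathcal L'$ and $m$, we write
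$$\mathcal N:=\mathcal L^m\otimes\mathcal L',\qquad a:=m\,a(\mathcal L)+a(\mathcal L').$$
We call the products $t^mt'$ the \textbf{chosen generators} of $\mathcal N^{-1}$. They satisfy $|\log\max\|t^mt'\||\leq a$, and there are at most $(d+1)^2$ of them on each $V'_\nu$.

\begin{lem}\label{Maximum}
There is a constant $c_0$, independent of $\mathcal L,\mathcal L'$ and $m$, such that for all $s\in \mathrm H^0(S,\mathcal N)$ we have
$$\sup_Q\|s\|\leq \exp(c_0a)\,\sup_P\|s\|.$$
\end{lem}

We need two notions. A function $f$ with values in $[-\infty,\infty)$ on an analytic space is called \textbf{psh} if $\exp(f)$ is locally a uniform limit of functions of the form $\max(|h_1|^{r_1},\ldots,|h_n|^{r_n})$, with $h_i$ holomorphic and $r_i\in\mathbb Q_{>0}$. This class is stable under finite maxima, sums, positive rational multiples and pullbacks. On a closed unit disc over a complete extension of $C$, a psh function attains its maximum at the Gauss point. Indeed we may assume the field algebraically closed, and apply the maximum principle for subharmonic functions to each residue disc, see \cite{BR} Chapter 8.

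A \textbf{Fubini-Study function} on $(\mathbb P^1)^d$ is a function $r\log\max_i\|f_i\|$, where $r\in\mathbb Q_{>0}$ and the $f_i$ are finitely many sections of some $\mathcal O(n,\ldots,n)$ without common zero, measured in the standard metric. These functions are stable under sums and maxima, and they separate points. By the lattice version of the Stone-Weierstrass theorem, their differences are dense among continuous functions. On a fiber of the projection $\mathrm{pr}_i$ which forgets the coordinate $z_i$, a Fubini-Study function is psh on each of the two closed discs $|z_i|\leq1$ and $|z_i|\geq1$.

\begin{proof}
For $y\in W_j$ we define
$$u(y):=\log\max_{\pi^{-1}(y)}\|s\|,\qquad u_j(y):=\log\max_{\hat y}\max_t|(st)(\hat y)|,$$
where $\hat y$ runs over the fiber of $\widehat W_j$ at $y$, and $t$ over the chosen generators of $\mathcal N^{-1}$ on $\widehat W_j$. We have $u-a\leq u_j\leq u+a$. If $h$ is a function on a finite étale cover of $W_j$ with characteristic polynomial $Y^n+\sum h_iY^{n-i}$, then the maximum of $|h|$ on the fibers is $\max_i|h_i|^{1/i}$. It follows that $u_j$ is psh.

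We glue the $u_j$ by the classical device of \cite{richberg}. Choose compact sets $E_j$ in the interior of $W_j$, whose interiors still cover $T$. Choose continuous functions $\theta_j<0$ on $(\mathbb P^1)^d$ such that $\theta_j<-2$ outside the interior of $E_j$, and $\max_j\theta_j>-1$ on $T$. By density we may assume that $\theta_j=\psi_j-\psi$, where $\psi_j$ and $\psi$ are Fubini-Study functions and $\psi$ does not depend on $j$. None of these choices involves the line bundles. For $y\in T$, let
$$v(y):=\max_{j\,:\,y\in W_j}\big(u_j(y)+2a\theta_j(y)\big).$$
An index with $\theta_j(y)>-1$ contributes at least $u(y)-3a$, whereas an index with $y\notin E_j$ contributes at most $u(y)-3a$. Hence $u-3a\leq v\leq u+a$. Moreover, near a given point $y_0\in T$ the maximum may be taken over the indices $j$ such that $y_0\in E_j$. Thus $v+2a\psi$ is locally a maximum of functions $u_j+2a\psi_j$.

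Let $y\in\mathbb D_R^d$. The fiber of $\mathrm{pr}_i$ through $y$ is a projective line contained in $T$. Let $g_i(y)\in\mathbb D_R^d$ be its Gauss point. The function $v+2a\psi$ is psh on both closed discs $|z_i|\leq 1$ and $|z_i|\geq 1$ of this line, so it is maximal at $g_i(y)$. We obtain
$$u(y)\leq u(g_i(y))+(4+4\sup|\psi|)\,a.$$
Since $g_d\circ\cdots\circ g_1(y)=\xi$, the lemma holds with $c_0=d(4+4\sup|\psi|)$.
\end{proof}

\subsection{The dimension of the spaces of sections}

\begin{proof}[Proof of Proposition \ref{Dimension}]
For each $\nu$, choose a finite surjective map $V'_\nu\to\mathbb D^d$. It is flat, so that $\mathcal O(V'_\nu)$ is a direct summand of a finite free $\mathcal O(\mathbb D^d)$-module. Since $S$ has no boundary, $V_\nu$ lies in the interior of $V'_\nu$ relative to $C$. Its image thus lies in the union of the open residue polydiscs, see \cite{berkovich} Section 2.5. It is compact and connected, so after a translation it lies in $\mathbb D_r^d$ for some $r<1$. We take the same $r$ for all $\nu$.

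Let $I_{\nu,n}\subset\mathcal O(V_\nu')$ be the subspace of functions whose coordinates in the free module vanish to order at least $n$ at the origin. There is a constant $c_1$ such that for all $n\geq1$, this subspace has codimension at most $c_1n^d$ and
$$\sup_{V_\nu}|h|\leq c_1r^n\sup_{V'_\nu}|h|\qquad\text{for all }h\in I_{\nu,n}.$$
Let $s\in \mathrm H^0(S,\mathcal N)$, and assume that $st\in I_{\nu,n}$ for every $\nu$ and every chosen generator $t$ on $V'_\nu$. By Lemma \ref{Maximum},
$$\sup_P\|s\|\leq c_1r^n\exp(2a)\sup_Q\|s\|\leq c_1r^n\exp((c_0+2)a)\sup_P\|s\|.$$
We may choose $n$ bounded by a constant multiple of $a$ such that $c_1r^n\exp((c_0+2)a)<1$. Then $s$ vanishes on $P$, hence on $Q$, hence on the connected space $S$. The number of linear conditions imposed on $s$ is at most a constant multiple of $n^d$, which concludes the proof.
\end{proof}

\begin{corol}\label{FunctionField}
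The field $\Mer(S)$ has transcendence degree at most $d$ over $C$. If equality holds, then it is finitely generated.
\end{corol}

\begin{proof}
Let $f_1,\ldots,f_n\in\Mer(S)$ be algebraically independent, and let $\mathcal L$ be the line bundle attached to the sum of their polar divisors. The polynomials of degree at most $m$ in the $f_i$ give $\binom{m+n}{n}$ independent sections of $\mathcal L^m$. Hence $n\leq d$. Assume that $n=d$, and let $f\in\Mer(S)$ have degree $N$ over $C(f_1,\ldots,f_d)$. Multiplying these polynomials by $1,f,\ldots,f^{N-1}$ gives $N\binom{m+d}{d}$ independent sections of $\mathcal L^m\otimes\mathcal L'$, for some $\mathcal L'$ independent of $m$. Letting $m$ go to infinity, we find $N\leq d!\,c\,a(\mathcal L)^d$. This bound does not depend on $f$, so the extension is finite by the primitive element theorem.
\end{proof}

For $\mathbf m\in\mathbb Z^\Sigma$, let $\mathcal O(\mathbf m)$ be the corresponding $\SL_2(C)^\Sigma$-equivariant line bundle on $(\mathbb P^1)^\Sigma$.

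\begin{corol}\label{Invariant}
Let $s$ be a non-zero $\Gamma$-invariant meromorphic section of $\mathcal O(\mathbf m)$ on $\Omega$. Then $\mathbf m=0$ and $s$ is constant.
\end{corol}

\begin{proof}
By Corollary \ref{FunctionField}, $\Mer(\Omega)$ is algebraic over $C(z_1,\ldots,z_d)$. Thus $s$ satisfies a unique equation $s^n+\sum_{i=1}^n s_is^{n-i}=0$ of minimal degree, where $s_i$ is a rational section of $\mathcal O(i\mathbf m)$, and we have $s_n\neq0$. By uniqueness the $s_i$ are invariant under $\Gamma$. By Zariski density they are invariant under $\SL_2(C)^\Sigma$, which acts transitively. Hence $s_n$ has neither zeros nor poles, so that $\mathbf m=0$. The $s_i$ are then constant, and so is $s$.
\end{proof}

\section{Algebraization of the tower}

Consider the fields
$$\mathcal F_K:=\Mer(S_K),\qquad\mathcal F:=\bigcup_K\mathcal F_K.$$
The group $G$ acts on $\mathcal F$ by $(gf)(x)=f(xg)$, and by Galois descent we have $\mathcal F^K=\mathcal F_K$. The fiber product $M_K\times_\Omega M_K$ relative to $\pdR$ is the disjoint union of the Hecke correspondences $M_{K\cap gKg^{-1}}$. By étale descent, a $G$-invariant element of $\mathcal F$ therefore comes from a $\Gamma$-invariant meromorphic function on $\Omega$. According to Corollary \ref{Invariant}, we have $\mathcal F^G=C$.

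\emph{Until the end of Section 5.1, we assume that $\mathcal F\neq C$ and we fix a torsion-free open compact subgroup $K\subset G$.} The kernel of the action of $G$ on $\mathcal F$ is a proper normal subgroup, so it is contained in $\{\pm1\}$. Thus $K$ acts faithfully, and $\mathcal F/\mathcal F_K$ is a Galois extension with group $K$.

\begin{lem}\label{Rank}
There exist $f_1,\ldots,f_d\in\mathcal F_K$ such that $df_1\wedge\cdots\wedge df_d\neq0$. In particular, $\mathcal F_K$ is finitely generated of transcendence degree $d$.
\end{lem}

\begin{proof}
Assume that the differentials of the elements of $\mathcal F_K$ have generic rank less than $d$. We may then find a polydisc in $S_K$, with coordinates $w_1,\ldots,w_d$, on which $\partial f/\partial w_d=0$ for all $f\in\mathcal F_K$. Let $(K_n)_n$ be a basis of open normal subgroups of $K$. Let $h_n$ generate $\mathcal F_{K_n}$ over $\mathcal F_K$, with minimal polynomial $P_n=\prod_{g\in K/K_n}(Y-gh_n)$. By Baire's theorem, there is a $C$-point $y$ of the polydisc at which, for all $n$, the coefficients of $P_n$ are holomorphic and its discriminant is non-zero.

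Let $D$ be the disc through $y$ in the direction of $w_d$. The coefficients of $P_n$ restrict to meromorphic functions on $D$ with zero derivative, hence to constants. Let $D_n$ be the preimage of $D$ in $S_{K_n}$. The function $h_n$ is holomorphic wherever the coefficients of $P_n$ are. Thus, away from a finite set which does not meet the fiber of $y$, it is holomorphic on $D_n$ and takes finitely many values. It is therefore constant on each connected component of $D_n$. On the other hand, it separates the points above $y$. It follows that $D_n\to D$ is split for all $n$, in contradiction with Lemma \ref{NoDisc}. The last assertion follows from Corollary \ref{FunctionField}.
\end{proof}

The extension $\mathcal F/\mathcal F_K$ could a priori ramify along infinitely many divisors of an algebraic model. We exclude this by counting logarithmic forms, in the manner of \cite{jouanolou}.

\begin{prop}\label{Model}
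There exist a smooth quasi-projective variety $U$ over $C$ with function field $\mathcal F_K$, and an analytic hypersurface $H\subset S_K$, with the following properties.
\begin{enumerate}[label=\upshape(\arabic*),noitemsep]
\item The identification of function fields defines an étale map $\varphi:S_K\setminus H\to U^{\mathrm{an}}$.
\item For every open subgroup $K'\subset K$, the normalization $U_{K'}$ of $U$ in $\mathcal F_{K'}$ is étale over $U$. Its pullback by $\varphi$ is the restriction of $S_{K'}\to S_K$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $U_0$ be a smooth affine model of $\mathcal F_K$ whose ring of functions is generated by $f_1,\ldots,f_n$, the first $d$ of them being as in Lemma \ref{Rank}. Let $H$ be the reduced hypersurface formed by the poles of the $f_i$ and the zeros of $df_1\wedge\cdots\wedge df_d$. We obtain an étale map $\varphi:S_K\setminus H\to U_0^{\mathrm{an}}$. Let $\overline U$ be a smooth projective compactification of $U_0$.

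Let $D_1,\ldots,D_N$ be distinct prime divisors of $\overline U$ which do not meet the image of $\varphi$. Each linear relation $\sum \lambda_i[D_i]=0$ in $\mathrm H^1(\overline U,\Omega^1_{\overline U})$ gives a rational $1$-form which is locally the sum of a regular form and of $\sum\lambda_i\,dh_i/h_i$, where $h_i$ is an equation of $D_i$. Its pullback is meromorphic on $S_K$ and holomorphic outside $H$. Since $\overline U$ is projective, $\varphi$ extends to a map to $\overline U{}^{\mathrm{an}}$ at a general point of each component of $H$. The pullback therefore has at most simple poles. We deduce that
$$N\leq\dim \mathrm H^1(\overline U,\Omega^1_{\overline U})+\dim \mathrm H^0(S_K,\Omega_{S_K}^1(H)).$$
As $\pdR$ is étale and $\Gamma$-equivariant, $\Omega^1_{S_K}$ is a direct sum of line bundles. The right-hand side is thus finite by Proposition \ref{Dimension}. Let $U$ be the complement in $U_0$ of the finitely many prime divisors which do not meet the image of $\varphi$. Then (1) holds.

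It is enough to prove (2) when $K'$ is normal in $K$. Let $D$ be a prime divisor of $U$. It meets the image of $\varphi$, so we may choose an irreducible component of its preimage in $S_{K'}$. Since $\varphi$ and $S_{K'}\to S_K$ are étale, the order of vanishing along this component is a $\mathbb Z$-valued valuation of $\mathcal F_{K'}$ extending $\mathrm{ord}_D$. Hence $D$ is unramified. By purity of the branch locus, $U_{K'}\to U$ is a $K/K'$-torsor. The regular functions on $U_{K'}$ are locally integral over those on $U$, so they are holomorphic at the corresponding points of $S_{K'}$. This gives a map of $K/K'$-torsors from the restriction of $S_{K'}$ to $\varphi^*U_{K'}$, and such a map is an isomorphism.
\end{proof}

\section{The monodromy of the tower}

\subsection{A local system of rank two}

We say that $x\in M(C)$ is \textbf{regular} if its image in $S_K$ lies outside $H$. Such a point determines a point $u_\infty$ of $U_\infty:=\varprojlim U_{K'}$, lying over some $u\in U(C)$. Using $C\simeq\mathbb C$ we view $U$ as a complex variety. The $K$-torsor $U_\infty\to U$ gives a representation of the topological fundamental group
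$$\rho_x:\pi_1(U(\mathbb C),u)\to K\subset \SL_2(F).$$
Its image $\Delta_x$ is finitely generated, and it is dense in $K$ because the $U_{K'}$ are connected. Up to conjugation in $K$, it does not depend on $x$.

We recall the classification of local systems of rank two. It is due to Corlette and Simpson (\cite{CS} Theorems 1 and 2) when the monodromy at infinity is quasi-unipotent. This hypothesis was removed in \cite{LPT} Theorem A and Corollary B.

\begin{theo}\label{RankTwo}
Let $Y$ be a smooth connected complex quasi-projective variety, and let $\rho:\pi_1(Y)\to \SL_2(\mathbb C)$ have Zariski dense image. Then the projectivization of $\rho$ is the pullback either of a representation of the fundamental group of an orbicurve, or of a tautological representation on a polydisc Shimura stack. In the second case, the traces of $\rho$ are algebraic integers and $\rho$ underlies a polarized complex variation of Hodge structure.
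\end{theo}

\begin{prop}\label{Integral}
The traces of the elements of $\Delta_x$ are algebraic integers. For every field embedding $\sigma:F\to\mathbb C$, the representation $\sigma\circ\rho_x$ underlies a polarized complex variation of Hodge structure.
\end{prop}

\begin{proof}
We must exclude the first case of Theorem \ref{RankTwo} for $\sigma\circ\rho_x$. Assume that it holds. Since $-1\notin K$, the representation $\rho_x$ is trivial on the components of a general fiber of a map from $U$ to a curve. All the coverings $U_{K'}$ split over such a fiber, which has dimension at least $d-1\geq1$. The image of $\varphi$ is Zariski dense, so it contains a smooth $C$-point of such a fiber. A small disc in the fiber through this point lifts to $S_K\setminus H$. By Proposition \ref{Model} (2), it contradicts Lemma \ref{NoDisc}.
\end{proof}

We will use the following standard facts, see \cite{vinberg} and \cite{MR} Chapter 3. Let $\Lambda$ be a finitely generated Zariski dense subgroup of $\SL_2(F)$, and let $\Lambda^{(2)}$ be the subgroup of finite index generated by the squares. The \textbf{invariant trace field} $k_\Lambda$ is generated by the elements $\tr(\lambda)^2$ for $\lambda\in\Lambda$. It is also generated by the traces of any subgroup of finite index of $\Lambda^{(2)}$. All these subgroups span the same quaternion algebra $A_\Lambda\subset \mathrm M_2(F)$ over $k_\Lambda$. If the traces of $\Lambda^{(2)}$ lie in a Dedekind ring with fraction field $k_\Lambda$, then $\Lambda^{(2)}$ spans an order over this ring.

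We write $k$ for the invariant trace field of $\Delta_x$. By Proposition \ref{Integral} it is a number field, and it does not depend on $x$. Let $\mathfrak p$ be the prime defined by the inclusion $k\subset F$. We define
$$\Theta:=\big\{c\in F\;\big|\;c^2\in\mathcal O_k[1/\mathfrak p]\text{ and }\sigma(c)\in[-2,2]\text{ for all embeddings }\sigma:F\to\mathbb C\big\}.$$

\subsection{Fixed points of Hecke correspondences}

\begin{prop}\label{FixedPoint}
Let $x$ be a regular point, and let $\gamma\in\Gamma$ and $g\in G$ satisfy $\gamma x=xg$. Then $\tr(g)\in\Theta$.
\end{prop}

We begin by describing the correspondence defined by $g$ near $x$. Let $K':=K\cap gKg^{-1}$, let $\alpha:U_{K'}\to U$ be the natural map and let $u'\in U_{K'}$ be the image of $u_\infty$.

\begin{lem}\label{Correspondence}
There exist a Zariski open neighborhood $U'\subset U_{K'}$ of $u'$ and a morphism $\beta:U'\to U$ such that $\beta(u')=u$ and
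$$\rho_x\circ\beta_*=g^{-1}(\rho_x\circ\alpha_*)\,g\qquad\text{on }\pi_1(U'(\mathbb C),u').$$
In particular, we have $g^{-1}(\Delta_x\cap gKg^{-1})g\subset\Delta_x$.
\end{lem}

\begin{proof}
By Proposition \ref{Model}, at each level the algebraic and the analytic local rings at the images of $x$ have the same completion. By faithful flatness, an element of $\mathcal F$ is regular at $u_\infty$ if and only if it is holomorphic at $x$. The element $g$ fixes the image of $x$ in $\Gamma\backslash M$. It thus preserves the local ring of $U_\infty$ at $u_\infty$.

We have $g\mathcal F_K\subset\mathcal F_{K'}$, and this inclusion defines a rational map $\beta$ from $U_{K'}$ to $U$. By the above, it is regular on a neighborhood $U'$ of $u'$ and it sends $u'$ to $u$. Let $U'_\infty$ be the preimage of $U'$ in $U_\infty$. By normalization, the automorphism $g$ of $\mathcal F$ defines a lift $\widetilde\beta:U'_\infty\to U_\infty$ of $\beta$. It fixes $u_\infty$, and $\widetilde\beta(yh)=\widetilde\beta(y)\,g^{-1}hg$ for all $h\in K'$. This gives the relation between the monodromies. Lastly, $U'$ is a dense open subset of the connected covering $U_{K'}$, so the image of $\rho_x\circ\alpha_*$ is $\Delta_x\cap K'$.
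\end{proof}

\begin{proof}[Proof of Proposition \ref{FixedPoint}]
Let $\sigma:F\to\mathbb C$, and let $\mathbb V$ be the polarized variation of Hodge structure on $U$ with monodromy $\sigma\circ\rho_x$. By the lemma, the local systems $\alpha^*\mathbb V$ and $\beta^*\mathbb V$ on $U'$ are related by an isomorphism whose fiber at $u'$ is the automorphism $\sigma(g)$ of $\mathbb V_u$. They are irreducible. On an irreducible local system over a quasi-projective variety, a polarizable variation is unique up to a shift of the indices (\cite{deligne} Proposition 1.13), and its polarization is unique up to a scalar. Hence $\sigma(g)$ is a similitude of the positive definite Hodge metric on $\mathbb V_u$. Its determinant is $1$, so it lies in the special unitary group and $\sigma(\tr(g))\in[-2,2]$.

We now write $\Delta:=\Delta_x$ and $A:=A_\Delta$. By the lemma, conjugation by $g^{-1}$ sends a subgroup of finite index of $\Delta^{(2)}$ into $\Delta^{(2)}$. It therefore preserves $A$. By the Skolem-Noether theorem, $g$ is a scalar multiple of some $b\in A^\times$. In particular $\tr(g)^2=\tr(b)^2/\det(b)$ belongs to $k$.

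Let $v\neq\mathfrak p$ be a finite place of $k$, possibly above $p$. The group $\Delta^{(2)}$ lies in an $\mathcal O_k$-order $\mathcal O$ of $A$. It is Zariski dense and its invariant trace field is $k$. By the strong approximation theorem of \cite{weisfeiler,pink}, its closure in $\SL_1(A_v)\times \SL_1(A_{\mathfrak p})$ is open. It thus contains $N\times\{1\}$ for some open subgroup $N\subset \SL_1(A_v)$. Let $h\in N$, and let $\delta_i\in\Delta^{(2)}$ converge to $(h,1)$. Let $n\in\mathbb Z$. Since $\gamma^nx=xg^n$, the lemma applies to $g^n$. For $i$ large we have $\delta_i\in g^nKg^{-n}$, whence $g^{-n}\delta_ig^n\in\Delta$ and $b^{-n}\delta_i^2b^n\in\mathcal O$. In the limit, we obtain
$$b^{-n}h^2b^n\in\mathcal O_v\qquad\text{for all }h\in N\text{ and }n\in\mathbb Z.$$
The elements $h^2$ span $A_v$, so the powers of $\mathrm{Ad}(b)$ are bounded on $A_v$. The trace of $\mathrm{Ad}(b)$ on $A$, which is $\tr(g)^2$, is therefore integral at $v$.
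\end{proof}

\section{Arithmeticity of the lattice}

\subsection{The traces of $\Gamma$}

Since $\Gamma$ is discrete and torsion-free, every $\gamma\neq1$ in $\Gamma$ is hyperbolic. It has an attracting fixed point $\gamma^+$ and a repelling fixed point $\gamma^-$ in $\mathbb P^1(F)$. Two elements with a common fixed point have a unipotent commutator, so they commute and have the same fixed points. As $\Gamma$ is cocompact, the pairs $(\gamma^+,\gamma^-)$ are dense in $\mathbb P^1(F)^2$.

\begin{lem}\label{Good}
There is a non-empty open subset $\mathcal U\subset\mathbb P^1(F)^2$ such that $\tr(\gamma)\in\Theta$ for all $\gamma\in\Gamma\setminus\{1\}$ with $(\gamma^+,\gamma^-)\in\mathcal U$.
\end{lem}

\begin{proof}
Write $\Sigma=\Sigma_1\sqcup\Sigma_2$ with $\#\Sigma_1=\#\Sigma_2=e$, and consider the point
$$x_0:=\begin{pmatrix}\prod_{\tau\in\Sigma_1}t_\tau&0\\0&\prod_{\tau\in\Sigma_2}t_\tau\end{pmatrix}\in M(C).$$
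The set $J^{\mathrm{reg}}$ of all $h\in J$ such that $hx_0$ is regular is open. We claim that it is not empty. Let $\ell_1,\ell_2\subset F^2$ be the coordinate lines. The component of $\pdR(hx_0)$ of index $\tau$ is $\tau(h\ell_2)$ if $\tau\in\Sigma_1$, and $\tau(h\ell_1)$ if $\tau\in\Sigma_2$. The map $\pdR$ provides local coordinates on $S_K$ at the image of $x_0$. In these coordinates, the orbit of a neighborhood of $1\in J$ contains all the points
$$\big((\tau(y_1))_{\tau\in\Sigma_1},(\tau(y_2))_{\tau\in\Sigma_2}\big)$$
with $y_1,y_2\in F$ small. This formula defines a surjective linear map $F^2\otimes_{\mathbb Q_p}C\to C^\Sigma$. Hence a convergent power series which vanishes at all these points is zero. The orbit is thus not contained in $H$, which proves the claim.

Let $\mathcal U:=\{(h\ell_1,h\ell_2)\mid h\in J^{\mathrm{reg}}\}$. If $(\gamma^+,\gamma^-)=(h\ell_1,h\ell_2)$, then $g:=h^{-1}\gamma h$ is diagonal and commutes with $x_0$. We have $\gamma(hx_0)=(hx_0)g$, and Proposition \ref{FixedPoint} gives $\tr(\gamma)=\tr(g)\in\Theta$.
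\end{proof}

\begin{prop}\label{AllTraces}
For every $\delta\in\Gamma$, we have $\tr(\delta)\in\Theta$.
\end{prop}

\begin{proof}
We may assume that $\delta\neq1$. Choose $\gamma\in\Gamma$ such that $(\gamma^+,\gamma^-)\in\mathcal U$ and $\delta$ fixes neither $\gamma^+$ nor $\gamma^-$. No power $\delta^j$ sends $\gamma^+$ to $\gamma^-$. Otherwise $\delta^j\gamma\delta^{-j}$ and $\gamma$ would have the same fixed points, so that $\delta^j$ would exchange them and have order $4$. The group $\delta^{\mathbb Z}$ acts properly discontinuously outside its fixed points. We may thus find disjoint open compact neighborhoods $N^\pm$ of $\gamma^\pm$ such that $N^+\times N^-\subset\mathcal U$, and $\delta^jN^+\cap N^-=\emptyset$ for all $j\in\mathbb Z$.

Choose $n\geq1$ such that $\gamma^n$ maps the complement of $N^-$ into $N^+$. The same then holds for $\gamma^n\delta^j\gamma^n$, for every $j$. Taking $N^\pm$ small enough not to cover $\mathbb P^1(F)$, we see that this element is non-trivial, with attracting point in $N^+$ and repelling point in $N^-$. By Lemma \ref{Good},
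$$c_j:=\tr(\gamma^{2n}\delta^j)\in\Theta\qquad\text{for all }j\in\mathbb Z.$$
Let $\lambda^{\pm1}\in F$ be the eigenvalues of $\delta$. We have $c_j=\mu\lambda^j+\mu'\lambda^{-j}$ with $\mu,\mu'\in F$. These coefficients are not both zero, since $c_0$ is the trace of a hyperbolic element. In particular $(c_j^2)_j$ is unbounded in $F$, hence not constant. It lies in $k$ and satisfies
$$c_{j+2}^2-c_{j-1}^2=(\tr(\delta)^2-1)(c_{j+1}^2-c_j^2).$$
It follows that $\tr(\delta)^2\in k$, and that $\lambda,\mu,\mu'$ are algebraic. At any place of $k(\lambda,\mu,\mu')$ which is not above $\mathfrak p$, finite or infinite, the sequence $(c_j)_{j\in\mathbb Z}$ is bounded. Thus $\lambda$ has absolute value $1$ at all these places, and $\tr(\delta)=\lambda+\lambda^{-1}\in\Theta$.
\end{proof}

\begin{prop}\label{IsArithmetic}
The group $\Gamma$ is arithmetic.
\end{prop}

\begin{proof}
By Proposition \ref{AllTraces}, the field $k_\Gamma$ is a totally real subfield of $k$. Its closure in $F$ is a $\mathbb Q_p$-subspace containing the traces of $\Gamma^{(2)}$. By Zariski density in $\mathrm{Res}_{F/\mathbb Q_p}\SL_2$, this closure is $F$. Let $\mathfrak p_\Gamma$ be the prime below $\mathfrak p$. The traces of $\Gamma^{(2)}$ lie in $\mathcal O_{k_\Gamma}[1/\mathfrak p_\Gamma]$, so that $\Gamma^{(2)}$ spans an order $\mathcal O\subset A_\Gamma$ over this ring.

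At a real place of $k_\Gamma$, the traces of $\Gamma^{(2)}$ are bounded. Since this group spans $A_\Gamma$ and the trace form is non-degenerate, it is itself bounded there. If $A_\Gamma$ were split at this place, $\Gamma^{(2)}$ would be conjugate to a subgroup of $\mathrm{SO}(2)$, hence abelian. Therefore $A_\Gamma$ is totally definite, and $\mathcal O^1$ is discrete in $\SL_2(F)$. It contains the cocompact subgroup $\Gamma^{(2)}$, necessarily with finite index.
\end{proof}

\subsection{Proof of the main results}

We no longer assume that $\mathcal F\neq C$, and $K\subset G$ is any open compact subgroup.

\begin{theo}\label{Main}
If $\Gamma$ is not arithmetic, then $\Mer(S_K)=C$. If $\Gamma$ is arithmetic, then $\Mer(S_K)$ is finitely generated of transcendence degree $d$ over $C$.
\end{theo}

\begin{proof}
The first statement is Proposition \ref{IsArithmetic}. The second follows from $p$-adic uniformization in the usual way. Let $k,A$ and $\mathcal O$ now be as in Definition \ref{Arithmetic}. Through $C\simeq\mathbb C$, the set $\Sigma$ gives $d$ real places of $k$. Since $d$ is even, there is a quaternion algebra $B$ over $k$ with the same finite ramification as $A$, whose split real places are exactly these. Using an imaginary quadratic field in which $p$ splits, one attaches to $B$ a unitary PEL Shimura datum with derived group $\mathrm{Res}_{k/\mathbb Q}\SL_1(B)$, see for instance \cite{TX} Section 3. Its group of $\mathbb Q_p$-points is $\mathbb Q_p^\times\times\prod_{v|p}B_v^\times$. The factors other than $B_{\mathfrak p}^\times$ contribute zero-dimensional spaces to the basic Rapoport-Zink tower, whose connected components are therefore copies of $M$. The quasi-isogenies of a basic point form a group with derived group $\mathrm{Res}_{k/\mathbb Q}\SL_1(A)$.

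By the uniformization theorem (\cite{RZ} Theorem 6.36), there is an étale map from $M_K$ to the analytification of a $d$-dimensional Shimura variety, which is invariant under a congruence subgroup of $\mathcal O^1$. It is thus invariant under a normal subgroup $\Gamma'$ of finite index in $\Gamma$. The field $\Mer(\Gamma'\backslash M_K)$ has transcendence degree at least $d$, and so does its subfield $\Mer(S_K)$ of $\Gamma/\Gamma'$-invariants. We conclude by Corollary \ref{FunctionField}.
\end{proof}

A \textbf{meromorphic automorphic form of weight $\mathbf m\in\mathbb Z^\Sigma$} on $S_K$ is a $\Gamma$-invariant meromorphic section of $\pdR^*\mathcal O(\mathbf m)$ on $M_K$. Let $\mathcal M$ be the formal Rapoport-Zink space attached to our datum. Its generic fiber over $C$ is a disjoint union of $J$-stable copies of $M_{K_0}$, where $K_0=\SL_2(\mathcal O_F)$. We say that $\Gamma\backslash\mathcal M$ is \textbf{algebraizable} if it is the formal completion of a separated scheme, locally of finite type over the base ring, along a closed subset of its special fiber.

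\begin{corol}
Assume that $\Gamma$ is not arithmetic.
\begin{enumerate}[label=\upshape(\arabic*),noitemsep]
\item Every morphism from $S_K$ to the analytification of a $C$-scheme locally of finite type is constant.
\item The formal scheme $\Gamma\backslash\mathcal M$ is not algebraizable.
\item Every meromorphic automorphic form of weight $\mathbf m\neq0$ on $S_K$ is zero.
\end{enumerate}
\end{corol}

\begin{proof}
The Zariski closure of the image of a morphism as in (1) is irreducible, and its function field embeds in $\Mer(S_K)=C$. Hence it is a point. If $\Gamma\backslash\mathcal M$ were algebraizable, $S_{K_0}$ would be an analytic domain in such an analytification, which contradicts (1).

For (3), consider the space of meromorphic automorphic forms of weight $\mathbf m$ and of arbitrary level. It has dimension at most one over $\mathcal F=C$. The group $G$ is perfect, so it acts trivially on this space. As in Section 3, any such form then descends to a $\Gamma$-invariant meromorphic section of $\mathcal O(\mathbf m)$ on $\Omega$. It is zero by Corollary \ref{Invariant}.
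\end{proof}

\end{document}
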